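\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hd}[1]{\par\medskip\noindent\underline{#1}\quad}
\begin{document}

\begin{center}
\textbf{\large A Triple Exponential Bound for the Finite Sums Theorem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{\small A TRIPLE EXPONENTIAL BOUND FOR THE FINITE SUMS THEOREM}

Folkman, Rado and J.~H.~Sanders [2] independently extended Schur's theorem [1] as follows.\footnote{We write $[N]=\{1,\dots,N\}$. Logarithms are to base 2, and $\E$ denotes an average. The letter $C$ stands for a large absolute integer constant, which may change between occurrences. All constants implied by $O(\cdot)$ are absolute.}

\hd{Theorem 1.} For all $t,n\ge2$ there is a least integer $J(t,n)$ such that, whenever $[J(t,n)]$ is divided into $t$ classes, one class contains all the non-empty subset sums of some $n$ distinct positive integers.

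\medskip Our main result is a quantitative form of this theorem.

\hd{Theorem 2.} For all $t,n\ge2$,
\[
\log\log J(t,n)\le C^n\min\bigl\{\,t\,n^t,\ \ 2^{n^2}t^n(\log t)^{n+1}\bigr\}.
\]

\hd{Corollary 2.1.} $J(t,n)\le 2^{2^{2^{Cn+2t\log n}}}$. In particular $J(2,n)\le 2^{2^{2^{Cn}}}$.

\hd{Proof.} Use the first bound and $t\le n^t$. $\Box$

\medskip
Taylor [3] bounded $J(t,n)$ by a tower of height $O(tn)$. Balogh, Eberhard, Narayanan, Treglown and Wagner [4] proved $J(2,n)\ge2^{2^{n-1}/n}$, so one exponential now separates the upper and lower bounds. T.~Sanders [5], building on Shkredov and on Chapman and Prendiville [6], obtained bounds $\exp\exp(t^{c})$ for all partition regular systems, where $c$ depends on the system and is not estimated. Tracing his constants should give a tower of fixed height in $n$. However, he iterates Gowers's inverse theorem [7], whose constants lead to five exponentials even for arithmetic progressions.

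We replace that inverse theorem by a regularity lemma, Lemma 6. Its proof follows Gowers's plan of studying the large Fourier coefficients of derivatives, by Balog--Szemer\'edi and Bogolyubov arguments and induction on the dimension. The new point is a class of ``spectral families'' which is closed under every operation the induction needs, so that each dimension costs only a fixed power. Treating many frequencies at once by Schmidt's theorem [8] is an idea taken from Green and Tao [9].

\medskip
Let $\T=\mathbb R/\Z$, let $e(\theta)=e^{2\pi i\theta}$, and let $\|\theta\|$ be the distance from $\theta$ to the nearest integer. A \emph{cube} of side $M$ and step $d\ge1$ is a set $a+d[M]^m\subseteq\Z^m$. For $m=1$ it is a \emph{progression} of length $M$. We identify $[N]$ with $\Z_N$ when convenient. Norms and inner products on $\Z_N$ are normalized by averaging, and $\hat f(\theta)=\E_xf(x)e(-\theta x)$ for $\theta\in N^{-1}\Z/\Z$. The parameters $D,K,L,M,N$ are positive integers, with $K,M\ge2$.

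The first two lemmas are due to Weyl and to Schmidt. We prove them because we need their dependence on the degree.

\hd{Lemma 1.} Let $0<\delta\le1/2$ and $Q=\delta^{-C^D}$. If $|\E_{l\in[L]}e(\alpha l^D)|\ge\delta$, then $\|q\alpha\|\le Q/L^D$ for some $1\le q\le Q$.

\hd{Proof.} We may assume $L\ge\delta^{-C_0^D}$ for any fixed $C_0$, since otherwise $q=1$ works. Weyl differencing $D-1$ times gives
$\|D!\,h_1\cdots h_{D-1}\alpha\|\le1/(\eta_0L)$
for a proportion at least $\eta_0=(\delta/4)^{2^D}$ of $h\in[L]^{D-1}$.

Suppose that $\|h\beta\|\le\epsilon\le\eta/16$ for at least $\eta L\ge2$ values $h\in[L]$. Two of them differ by some $q\le2/\eta$, so $\theta=\|q\beta\|\le2\epsilon$. If $\theta>0$, each residue class mod $q$ contains at most $(2L\theta/q+2)(4\epsilon/\theta)$ of these values. Hence $\eta L\le8\epsilon L+8q\epsilon/\theta$, and $\theta\le32\epsilon/(\eta^2L)$.

We use this to remove the variables $h_i$ one at a time, each time fixing the most frequent $q$. One removal replaces the proportion $\eta$ by $\eta^2/8$ and the bound $\epsilon$ by $128\epsilon/(\eta^2L)$. It multiplies the coefficient of $\alpha$ by at most $4/\eta$. The side conditions hold because $L$ is large, and $D-1$ removals give the lemma. $\Box$

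\hd{Lemma 2.} Given $\alpha_1,\dots,\alpha_K\in\T$, there is $1\le l\le M^{K^{C^D}}$ with $\|l^D\alpha_i\|\le M^{-2}$ for all $i$.

\hd{Proof.} We use theta functions as in [9]. Put $R=M^{10K}$, and take $Q\ge R^{3K}$ from Lemma 1 with $\delta=R^{-3K}$. We prove the following by induction on $k$. If $\Lambda\subseteq R\Z^K$ is a lattice of rank $k$ with $\det\Lambda\le R^{2K-k}$, and $\alpha$ is in its real span, then
\[
\operatorname{dist}(l^D\alpha,\Lambda)\le\sqrt R+k\quad\text{for some }1\le l\le Q^{4k}.
\]
The lemma is the case $\Lambda=R\Z^K$, $\alpha=(R\alpha_i)$. The case $k=0$ is trivial.

Let $L=Q^{4k}$, and suppose the distance exceeds $\sqrt R$ for every $l\in[L]$. Poisson summation gives
\[
\det\Lambda\sum_{v\in\Lambda}e^{-\pi|x-v|^2}=\sum_{\xi\in\Lambda^*}e^{-\pi|\xi|^2}e(\xi\cdot x).
\]
Since $\sum_ve^{-\pi|x-v|^2/2}\le2^K$ for all $x$, the left side is at most $R^{2K}2^Ke^{-R}\le1/4$ at $x=l^D\alpha$. Poisson summation also gives $\sum_\xi e^{-\pi|\xi|^2/2}\le4^KR^{2K}\le R^{3K}/2$. Thus the terms with $|\xi|>R$ contribute at most $1/4$ on the right. Averaging over $l$, we find $\xi\in\Lambda^*$ with $0<|\xi|\le R$ and $|\E_le(l^D\xi\cdot\alpha)|\ge R^{-3K}$. So $\|q\xi\cdot\alpha\|\le Q/L^D$ for some $q\le Q$.

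Write $\xi=s\xi_0$ with $s\ge1$ and $\xi_0$ primitive, and put $\Lambda'=\Lambda\cap\xi_0^\perp$. Then
\[
1\le\det\Lambda'=|\xi_0|\det\Lambda\le R^{2K-k+1},
\]
so $|\xi_0|\ge1/Q$ and $s\le Q$. With $u=qs\le Q^2$ we can therefore write $u\alpha=v+\alpha'+\epsilon$, where $v\in\Lambda$, $\alpha'$ is in the span of $\Lambda'$, and $|\epsilon|\le Q^2/L^D$. The induction hypothesis for $\Lambda'$ and $u^{D-1}\alpha'$ gives some $l'\le L/Q^4$. Then $l=ul'$ works, since $l^D|\epsilon|\le1$. $\Box$

\medskip
Let $\mathcal W_m$ consist of the functions on $\Z^m$ whose restriction to each line parallel to an axis has the form $\sum_ic_ie(\theta_ix)$ with $\sum_i|c_i|\le1$. (We take $\mathcal W_0$ to be the unit disc.) A \emph{spectral family} on $\Z^m$ is a function $\sigma:\Z^m\times\Xi\to[0,1]$, where $\Xi$ is a finite subgroup of $\T$, such that $\sum_\xi\sigma(h,\xi)\le1$ for all $h$ and
\[
F_y(h)=\sum_\xi\sigma(h,\xi)e(y\xi)
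\]
belongs to $\mathcal W_m$ for every $y\in\Z$. We set $\sigma(h,\xi)=0$ for $\xi\notin\Xi$. Averages over $y$ are taken over a period.

Given $N$ and a spectral family $\sigma$ on $\Z$, restrict $\sigma$ and $F_y$ to $[N]=\Z_N$. On $\Z_N\times\Xi$ put $u*v(z)=N^{-1}\sum_{z'}u(z')v(z-z')$. Let $\tau_k$ be the $k$-fold convolution of $\frac12(\sigma(z)+\sigma(-z))$, and define
\[
\tau=\sum_{k\ge1}2^{-k}\tau_k,\qquad
\lambda(\theta)=\E_y\sum_{\theta'}|\hat F_y(\theta'+\theta)|^2|\hat F_y(\theta')|^2 .
\]
Note that $\sum_\xi\tau_k(x,\xi)\le1$ and $\sum_\theta\lambda(\theta)\le1$. For a family on $\Z^{m-1}\times\Z$ we make these definitions on each line $\{h\}\times\Z$, and write $\tau^h,\lambda^h$.

\hd{Remark.} (a) Spectral families are preserved by finite averages, by substitutions $h\mapsto a+dh$, and by pushing forward under $\xi\mapsto c\xi$, $c\in\Z$.

(b) The functions $(h,\theta)\mapsto\lambda^h(\theta)$ and, for fixed $x$, $(h,\xi)\mapsto\tau^h(x,\xi)$ are spectral families on $\Z^{m-1}$.

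\hd{Proof.} Part (a) is immediate; the push-forward replaces $F_y$ by $F_{cy}$. For (b), note that $\mathcal W_{m-1}$ is closed under products, conjugation and countable convex combinations. The transform $\sum_\xi\tau^h(x,\xi)e(y\xi)$ is built by these operations from the functions $F_y(h,x')$, $x'\in[N]$. So is
\[
\sum_\theta\lambda^h(\theta)e(u\theta)=\E_y\bigl|\E_{x\in\Z_N}F_y(h,x+u)\overline{F_y(h,x)}\bigr|^2.\qquad\Box
\]

The next lemma says that the large frequencies of $\sigma$ vary linearly along suitable progressions. The intercept, the slope and the errors are all large frequencies of $\tau$.

\hd{Lemma 3.} Let $\sigma$ be a spectral family on $\Z$ and let $K_1=K^C$. All but at most $N/K$ points $x\in[N]$ have the following property. Suppose $\sigma(x,\xi)\ge1/K$, and suppose $d,L$ satisfy $\|d\theta\|\le1/(4L)$ whenever $\lambda(\theta)\ge1/K_1$. Then for each $0\le j\le L$ we can write
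\[
\xi=\alpha+j\zeta+\kappa_1+\dots+\kappa_j,
\]
where $\tau(x-jd,\alpha)$, $\tau(d,\zeta)$ and all the $\tau(0,\kappa_i)$ are at least $1/K_1$.

\hd{Proof.} The implied constants below do not depend on $K_1$, which is chosen last. Call $z\in\Z_N\times\Xi$ \emph{popular} if $\tau_k(z)\ge K^{-O(1)}$ for some $k=O(1)$. Two facts follow from the definition of $\tau_k$.
\begin{itemize}
\item[(i)] There are at most $K^{O(1)}N$ popular elements.
\item[(ii)] If $r=O(1)$ and $z=\pm z_1\pm\dots\pm z_r$ for at least $K^{-O(1)}N^{r-1}$ tuples of popular elements, then $z$ is popular.
\end{itemize}
Each use of (ii) worsens the constants, but these uses will be nested only to a bounded depth.

Let $\Gamma=\{(x,\xi)\in[N]\times\Xi:\sigma(x,\xi)\ge1/K\}$, so that $|\Gamma|\le KN$. It suffices to show that every $\Gamma_0\subseteq\Gamma$ with $|\Gamma_0|\ge N/K$ contains a point $(x,\xi)$ for which the conclusion holds for all admissible $d,L,j$.

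Put $u_y(x)=\sum_{\xi:(x,\xi)\in\Gamma_0}e(y\xi)$ on $[N]$, and $u_y=0$ elsewhere on $\Z$. Since $F_y\in\mathcal W_1$,
\begin{align*}
\frac{|\Gamma_0|}K\le\E_y\sum_xF_y(x)\overline{u_y(x)}
&\le\E_y\sup_\theta\Bigl|\sum_xu_y(x)e(\theta x)\Bigr|\\
&\le\Bigl(2N\,\E_y\sum_s\Bigl|\sum_xu_y(x+s)\overline{u_y(x)}\Bigr|^2\Bigr)^{1/4}.
\end{align*}
So $a-b=a'-b'$ has at least $K^{-O(1)}N^3$ solutions in $\Gamma_0$. Hence $a-b$ is popular for at least $K^{-O(1)}N^2$ pairs $(a,b)\in\Gamma_0^2$.

We use the lemma on paths of length three [10, Corollary 6.20]. It says that a bipartite graph of density at least $\epsilon$, with $v$ vertices on each side, has subsets $B,B'$ of the two sides, of size at least $(\epsilon/2)^{O(1)}v$, such that each pair in $B\times B'$ is joined by at least $(\epsilon/2)^{O(1)}v^2$ walks of length three. Apply it to the pairs just found. By (ii), all elements of $B-B'$ are popular, and then so are all elements of $B-B$. By (i) and Cauchy--Schwarz,
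\begin{equation}
c_1-c_2+c_3=c_4\ \text{ has at least $K^{-O(1)}N^3$ solutions in $B$.}
\end{equation}
For each such solution, $a-b+b'=(a-c_1)-(b-c_2)+(b'-c_3)+c_4$. So all elements of $B-B+B$ are popular.

Call $z$ \emph{close} if $z+b$ is popular for at least $K^{-O(1)}N$ elements $b\in B$. Zero is close, and close elements are popular by (ii). The identity $z-z'+a=(z+b)-(z'+b')+(a-b+b')$ and (ii) give a third fact.
\begin{itemize}
\item[(iii)] If $z,z'$ are close, then $z-z'+a$ is popular for every $a\in B$. In particular $z-z'$ is close.
\end{itemize}

We next find a close element with first coordinate $jd$. Put
\[
\nu(z)=\E_{b\in B}\sigma(z+b),\qquad T(x)=\sum_\xi\nu(x,\xi)^2 .
\]
We have $T(x)\le\max_\xi\nu(x,\xi)\le1$. So if $T(x)\ge K^{-O(1)}$, then some $(x,\xi)$ is close. By (1), $\hat T(0)\ge K^{-O(1)}$.

Let $V_y(x)=\sum_\xi\nu(x,\xi)e(y\xi)$. Then $T=\E_y|V_y|^2$ and $\hat V_y=\hat F_y\mu_y$, where $\mu_y(\theta)=\E_{(u,\zeta)\in B}e(\theta u-y\zeta)$. Here $|\mu_y|\le1$ and
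\[
\E_y\sum_\theta|\mu_y(\theta)|^2=N/|B|=:K'\le K^{O(1)}.
\]
Cauchy--Schwarz, applied to $\hat T(\theta)=\E_y\sum_{\theta'}\hat V_y(\theta'+\theta)\overline{\hat V_y(\theta')}$, gives
\[
\sum_\theta|\hat T(\theta)|\le K',\qquad|\hat T(\theta)|^2\le K'\lambda(\theta).
\]
If $0\le j\le L$, then $\cos(2\pi jd\theta)\ge0$ whenever $\lambda(\theta)\ge1/K_1$. Therefore
\begin{align*}
\E_xT(x+jd)T(x)&=\sum_\theta|\hat T(\theta)|^2\cos(2\pi jd\theta)\\
&\ge\hat T(0)^2-K'(K'/K_1)^{1/2}\ge\tfrac12\hat T(0)^2
\end{align*}
when $C$ is large. So there are two close elements whose first coordinates differ by $jd$. Their difference $s_j=(jd,\zeta_j)$ is close, with constants independent of $j$. Take $s_0=0$.

By (iii), each $s_i-s_{i-1}-s_1=(0,\kappa_i)$ is popular. So is $(x,\xi)-s_j=(x-jd,\alpha)$ for every $(x,\xi)\in B$. With $\zeta=\zeta_1$ this is the required representation. $\Box$

\hd{Lemma 4.} There are absolute constants $C_1,C_2$ for which the following holds with $E=E(m,D,K)=K^{C_1^DC_2^m}$. Let $\sigma$ be a spectral family on $\Z^m$ and let $N\ge M^{E+2}$. Then $[N]^m$ contains disjoint cubes\footnote{For $m=0$ a cube is the single point of $\Z^0$ together with a choice of step.} of side $M$, with steps at most $M^E$, such that all but at most $N^m/K$ points $h$ lie in a cube whose step $d$ satisfies
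\[
\|d^D\xi\|\le M^{-2}\quad\text{whenever }\sigma(h,\xi)\ge1/K .
\]

\hd{Proof.} We use induction on $m$, for all $D$ at once. The case $m=0$ is Lemma 2. Let $m\ge1$, and write points as $(h,x)\in[N]^{m-1}\times[N]$. Apply Lemma 3 on every line $\{h\}\times[N]$, with $10K$ in place of $K$, and discard the exceptional points. Thus $K_1=(10K)^C$. Put
\begin{gather*}
E'=E(m-1,D+1,K_1),\qquad b=4DE',\\
M_4=M^{K_1},\qquad M_i=M_{i+1}^b\ \ (i=1,2,3),\qquad M_0=N.
\end{gather*}
If $C_2$ is large in terms of $C_1$, then $E\ge4E'b^3K_1$. So $M^E\ge M_1^{4E'}$, and $M_{i-1}\ge M_i^{E'+2}$ for $1\le i\le4$.

Starting from $[N]^m$, with step $d_0=1$, we subdivide four times. At stage $i$, consider a current cube $Q\times I$ of side $M_{i-1}$ and step $d_{i-1}$. Let $x_0$ be the least element of the progression $I$. Take a family $\sigma'$ on $\Z^{m-1}$, a multiplier $c$ and a power $k$ from this table:
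\[
\begin{array}{c|cccc}
i&1&2&3&4\\\hline
\sigma'(h,\cdot)&\tau^h(0,\cdot)&\lambda^h&\tau^h(d_2,\cdot)&\tau^h(x_0,\cdot)\\
c&1&d_1&d_2^D&d_3^D\\
k&D&1&D+1&D
\end{array}
\]
Rescale $Q$ to $[M_{i-1}]^{m-1}$ and push $\sigma'$ forward by $c$. By the Remark, the induction hypothesis applies with parameters $k,K_1,M_i$. It gives subcubes of $Q$ of side $M_i$, each with a step $d_i=d_{i-1}l_i$, where $l_i\le M_i^{E'}$. For each subcube, cut $I$ into progressions of length $M_i$ and step $d_i$, omitting fewer than $l_iM_i$ points, and form the products. After discarding a proportion at most $2/K_1$ of $Q\times I$, each remaining point $(h,x)$ lies in a new cube for which
\[
\|c\,l_i^k\xi\|\le M_i^{-2}\quad\text{whenever }\sigma'(h,\xi)\ge1/K_1 .
\]

In all we discard a proportion at most $1/(10K)+8/K_1\le1/K$. Let $(h,x)$ survive, and let $\sigma((h,x),\xi)\ge1/K$. With the $x_0$ of stage 4 we have $x=x_0+sd_3=x_0+jd_2$, where $0\le s<M_3$ and $j=sl_3<M_2$. By stage 2, Lemma 3 applies with $d=d_2$ and $L=M_2$. Multiply its representation of $\xi$ by $d_4^D$. Stages 4, 3 and 1 control $\alpha$, $\zeta$ and the $\kappa_i$ respectively, and give
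\[
\|d_4^D\xi\|\le M_4^{-2}+s\,l_4^DM_3^{-2}+j(l_2l_3l_4)^DM_1^{-2}\le3M_4^{-2}\le M^{-2}.
\]
Also $d_4\le M_1^{4E'}\le M^E$. Finally, cut each cube into cubes of side $M$ with the same step. $\Box$

\medskip
A function \emph{of order} $m$ on $[N]$ is one of the form
\[
\phi(x)=\E_{h\in[N]^m}\,w(h)\prod_{\omega\in\{0,1\}^m,\ \omega\ne0}g_\omega(x+\omega\cdot h),
\]
where $w:[N]^m\to[-1,1]$ and $g_\omega:\Z\to[-1,1]$. An $(M,K)$-\emph{tiling} $\mathcal T$ of $[N]$ is a set of disjoint progressions of length $M$ in $[N]$ which cover all but at most $N/K$ points. Let $\Pi_{\mathcal T}f$ equal the mean of $f$ on each tile, and zero off the tiles. Then $\Pi_{\mathcal T}$ is an orthogonal projection and a contraction in $L^1$.

\hd{Lemma 5.} Let $N\ge M^{K^{C^m}}$. Given at most $K$ functions of order $m$ on $[N]$, there is an $(M,K)$-tiling $\mathcal T$ with $\|\phi-\Pi_{\mathcal T}\phi\|_1\le1/K$ for each of these functions $\phi$.

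\hd{Proof.} We construct by induction an exponent $S(m,K)\ge K$ such that $N\ge M^{S(m,K)}$ suffices. Functions of order 0 are constant, so $S(0,K)=K$ works. For $m\ge1$ put
\begin{gather*}
R=CK^2(m+1)^{m+1},\qquad K'=KR^4,\qquad L=M^{S(m-1,K')},\\
S(m,K)=S(m-1,K')\bigl(E(m-1,1,K')+2\bigr).
\end{gather*}
Since $\log K'\le9\log K+O(m^2)$, this recursion gives $S(m,K)\le K^{C^m}$.

Let $p=(m+1)N$. For each given $\phi$, regard the $g_\omega$ as functions on $[p]=\Z_p$, and extend $w$ by zero to $\Z_p^m$. For $h\in\Z_p^{m-1}$, with $\omega$ now ranging over $\{0,1\}^{m-1}$, put
\begin{gather*}
G_h(x)=\prod_\omega g_{(\omega,1)}(x+\omega\cdot h),\qquad c_h(x)=\E_{y\in\Z_p}w(h,y)G_h(x+y),\\
\Phi(x,h)=c_h(x)\prod_{\omega\ne0}g_{(\omega,0)}(x+\omega\cdot h),\qquad\psi(x)=\E_h\Phi(x,h).
\end{gather*}
Then $\phi=(m+1)^m\psi$ on $[N]$.

The function $\sigma(h,\xi)=|\hat G_h(\xi)|^2$ is a spectral family. Indeed, $F_y(h)=\E_xG_h(x+y)G_h(x)$, as a function of one coordinate $h_i$, has the form $\E_xU(x)V(x+h_i)$ with $|U|,|V|\le1$. Its Fourier coefficients therefore have absolute sum at most 1. By Parseval's identity,
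\begin{equation}
\|c_h(\cdot+u)-c_h\|_2^2\le\max_\xi\sigma(h,\xi)|e(u\xi)-1|^2 .
\end{equation}

A random choice and a variance bound give, for each $\phi$, shifts $s_1,\dots,s_{R^2}\in\Z_p^{m-1}$ with
\[
\E_h\E_x|\psi(x)-\E_i\Phi(x,h+s_i)|\le1/R .
\]
Average the families $\sigma(h+s_i,\xi)$ over $i$ and $\phi$. Apply Lemma 4 to this average on $[p]^{m-1}$, with power 1, parameter $K'$ and side $L$. By averaging, one of the resulting cubes $Q$, of step $d$ say, has both of these properties:
\begin{itemize}
\item[(a)] $\E_x|\psi(x)-\E_i\E_{h\in Q}\Phi(x,h+s_i)|=O(K/R)$ for every $\phi$.
\item[(b)] Outside a proportion $O(K/R)$ of $h\in Q$, we have $\|d\xi\|\le L^{-2}$ whenever $\sigma(h+s_i,\xi)\ge R^{-2}$ for some $i$ and $\phi$.
\end{itemize}
For $h$ as in (b) and $|j|<L$, (2) gives $\|c_{h+s_i}(\cdot+jd)-c_{h+s_i}\|_1=O(1/R)$.

Cut $[N]$ into progressions $I$ of step $d$ and length $L$, omitting at most $dL\le N/L$ points. On each $I$, replace $c_{h+s_i}$ by its mean over $I$. This changes the approximation in (a) by $O(K/R)$ in $L^1(\Z_p)$. Now $I$ and $Q$ have the same step and side. So, after $I$ is rescaled to $[L]$, the new approximation is an average of $R^2$ functions of order $m-1$.

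Apply the induction hypothesis, with parameter $K'$, to all these functions in each $I$. We obtain an $(M,K)$-tiling $\mathcal T$ of $[N]$. Each $\phi$ is within $O((m+1)^{m+1}K/R)\le1/(2K)$, in $L^1([N])$, of a function fixed by $\Pi_{\mathcal T}$. The lemma follows. $\Box$

\hd{Lemma 6.} Let $N\ge M^{K^{C^{m+1}}}$ and $f:[N]\to[0,1]$. There is a random $(M,K)$-tiling $\mathcal T$ such that $g=\E_{\mathcal T}\Pi_{\mathcal T}f$ satisfies $|\langle f-g,\phi\rangle|\le1/K$ for every $\phi$ of order $m$.

\hd{Proof.} We argue by duality, as in [11, 12]. Let $\phi$ lie in the convex hull of the functions of order $m$, which is compact and symmetric. By random sampling, $\phi$ is within $1/(2K)$ in $L^2$ of an average of $4K^2$ functions of order $m$. Lemma 5 for these functions gives a tiling with
\[
\langle f-\Pi_{\mathcal T}f,\phi\rangle=\langle f,\phi-\Pi_{\mathcal T}\phi\rangle\le\frac1{2K}+\frac1{4K^2}\le\frac1K .
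\]
There are finitely many tilings, so the minimax theorem gives one distribution on tilings which serves for all $\phi$. $\Box$

\medskip
We turn to finite sums. For a progression $W$ of step $d$ and length at least 2, put $W^\circ=d[\lfloor|W|^{1/2}\rfloor]$. If $W$ lies in a translate of $d'[L]$, then $W^\circ\subseteq d'[L]$. A \emph{chain} is a sequence $W_0,\dots,W_k$ of such progressions of positive integers, with $W_0$ of the form $d[L]$ and $W_i\subseteq W_{i+1}^\circ$. It follows that $W_i\subseteq W_j^\circ$ whenever $i<j$.

Fix $n\ge2$ and put $\beta=2^{-n-2}$. Let $A$ be a set of positive integers, and let $1/\rho\ge2$ be an integer. A progression is \emph{sparse} if $A$ has density less than $\rho$ on it. For $j\ge1$, call $W_j$ \emph{$M$-porous} for $A$ if it contains disjoint progressions of length $M$, each inside a translate of $W_0$, such that
\begin{itemize}
\item together they cover all but at most $\beta\rho|W_j|/2$ points, and
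\item the sparse ones cover at least $\beta|W_j|$ points.
\end{itemize}

\hd{Lemma 7.} Let $E=\rho^{-C^n}$, and let $W_0,\dots,W_n$ be a chain with $|W_0|\ge M^E$. If none of $W_1,\dots,W_n$ is $M$-porous for $A$, then $A$ contains all the non-empty subset sums of $n$ distinct positive integers.

\hd{Proof.} Let $d$ be the step of $W_0$, and put
\begin{gather*}
\gamma=(\rho/2)^{2^n},\qquad r=8n/\gamma,\qquad K=8(2r)^n(4/\gamma)^{n+1},\\
H=M^{K^{C^n}},\qquad N=rH,
\end{gather*}
with the $C$ of Lemma 6. If the constant in $E$ is large enough, then $|W_j|^{1/2}\ge|W_0|\ge N\ge8nK$ for $j\ge1$.

Call a tuple \emph{good} if all its non-empty subset sums lie in $A$. We show for $0\le m\le n$ that good tuples have density at least $(\gamma/4)^m$ in some cube $a+d[H]^m\subseteq W_1\times\dots\times W_m$. This suffices, since for $m=n$ the tuples with a repeated entry have density at most $n^2/H<(\gamma/4)^n$. The case $m=0$ is trivial.

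Suppose we have such a cube for some $m<n$. Let $w(h)$ be the indicator that $a+dh$ is good, and let $\delta\ge(\gamma/4)^m$ be its mean on $[H]^m$. Put $W=W_{m+1}$ and $X=\{x\in W:x+d[N]\subseteq W\}$. For $x\in X$, apply Lemma 6 to $f_x(y)=1_A(x+dy)$ on $[N]$, obtaining $\mathcal T_x$ and $g_x$. Extend $f_x$ and $g_x$ with period $N$. Let $b(x)$ be the expected proportion of $[N]$ covered by tiles of $\mathcal T_x$ on which $f_x$ has mean less than $\rho$. If $g_x(y)<\rho/2$, then with probability at least $1/2$ the point $y$ is uncovered or in such a tile. So
\[
\Pr_y\bigl(g_x(y)<\rho/2\bigr)\le2b(x)+2/K .
\]

For $u\in\Z_N$ let $X_u=\{x\in X:\lfloor x/d\rfloor\equiv u \pmod N\}$. The blocks $x+d[N]$, $x\in X_u$, are disjoint and omit at most $3|W|^{1/2}\le|W|/K$ points of $W$. Any outcome of their tilings therefore omits at most $2|W|/K\le\beta\rho|W|/2$ points. As $W$ is not porous, $N\sum_{x\in X_u}b(x)\le\beta|W|$. Averaging over $u$ gives $\sum_{x\in X}b(x)\le\beta|W|$.

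Choose $x\in W$ and $y\in\Z_N$ uniformly. Each $a_i$ is the difference of the elements $a_i+d$ and $d$ of $W^\circ$. So for each $\omega\in\{0,1\}^m$ we have $\Pr(x+\omega\cdot a\notin X)\le n|W|^{-1/2}\le1/K$. Thus for every $h$, with probability at least $1-2^m(2\beta+3/K)\ge1/2$,
\[
x+\omega\cdot a\in X\quad\text{and}\quad g_{x+\omega\cdot a}(y+\omega\cdot h)\ge\rho/2\qquad\text{for all }\omega .
\]
We can therefore fix $x$, with all $x+\omega\cdot a\in X$, such that
\[
\E_{y\in\Z_N}\E_{h\in[H]^m}\,w(h)\prod_\omega g_{x+\omega\cdot a}(y+\omega\cdot h)\ge\delta\gamma/2 .
\]

Replace the factors $g$ by the corresponding $f$ one at a time. At the vertex $\omega$, extend $w$ by zero to $\Z_N^m$, take $y+\omega\cdot h$ as the new base point, and change the sign of each $h_i$ with $\omega_i=1$. The error becomes $r^m$ times the inner product of $f_{x+\omega\cdot a}-g_{x+\omega\cdot a}$ with a function of order $m$. So the total error is at most $(2r)^m/K\le\delta\gamma/8$.

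The values $y>N-mH$ contribute at most $\delta m/r\le\delta\gamma/8$. For the other $y\in[N]$ there is no reduction mod $N$, and a non-zero term means that $(a+dh,\,x+dy)$ is good. Thus good tuples have density at least $\delta\gamma/4$ in $(a+d[H]^m)\times(x+d[N])$. This set is a disjoint union of $r$ cubes of side $H$, and one of them completes the induction. $\Box$

\hd{Proof of Theorem 2.} Suppose $[J]$ is divided into classes $A_1,\dots,A_t$, none of which contains all the non-empty subset sums of $n$ distinct positive integers. In each part, $E$ is the exponent of Lemma 7.

\smallskip\emph{The first bound.} Put $\rho_s=\frac12(\beta/2)^{t-s}$ and $\rho=\rho_0$. Let $E_0=1$ and $E_{s+1}=E(2E_s)^n$. We claim that for $0\le s\le t$ and all $M\ge2$, every progression $d[M^{E_s}]$ contains a progression of length $M$ on which $U_s=A_1\cup\dots\cup A_s$ has density at most $\rho_s$. This is trivial for $s=0$.

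Assume the claim for $s$. Put $L_1=M^{2E}$ and $L_{j+1}=L_j^{2E_s}$, so that $L_n^{E_s}=M^{E_{s+1}}$. Using the claim $n$ times, choose $W_n\subseteq d[M^{E_{s+1}}]$, and then $W_j\subseteq W_{j+1}^\circ$ for $j=n-1,\dots,1$, so that $|W_j|=L_j$ and $U_s$ has density at most $\rho_s$ on each $W_j$. Put $W_0=W_1^\circ$. By Lemma 7, some $W_j$ is $M$-porous for $A_{s+1}$. Its sparse progressions cover at least $\beta|W_j|$ points, so $U_s$ has density at most $\rho_s/\beta$ on one of them. On that progression $U_{s+1}$ has density at most $\rho_s/\beta+\rho\le\rho_{s+1}$. This proves the claim.

Since $U_t=[J]$ and $\rho_t=1/2$, the case $d=1$, $M=2$ gives $J<2^{E_t}$. Finally,
\[
\log E_t\le n^t(1+\log 2E)\le C^n\,t\,n^t .
\]

\smallskip\emph{The second bound.} Here we use the density increment scheme of [5, 6]. Put $\rho=1/(2t)$ and $S=\lceil C2^nt\log t\rceil$. Now let $E_0=E$ and $E_{j+1}=(2E_j)^S$. We claim that for all $M\ge2$ and every $P=d[M^{E_j}]\subseteq[J]$, there are a chain $W_0,\dots,W_j$ in $P$, a class $A$, and $M'\ge M$ such that
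\begin{itemize}
\item $|W_0|\ge(M')^E$, and $A$ has density at least $1/t$ on every $W_i$;
\item none of $W_1,\dots,W_j$ is $M'$-porous for $A$.
\end{itemize}
For $j=0$ take $W_0=P$, $M'=M$ and the most frequent class.

Assume the claim for $j$, and let $|P|=M^{E_{j+1}}$. Put $M_S=M$ and $M_i=M_{i+1}^{2E_j}$. We run at most $S$ rounds. Before round $i$ we have a progression $P_i\subseteq P$ of the form $d'[L]$ with $L\ge M_i^{E_j}$. For some classes $A$ we also have a progression $V_A\subseteq P$, with $P_i\subseteq V_A^\circ$, on which $A$ has density at least $1/t$. Initially $P_1=P$ and no $V_A$ is defined.

In round $i$, apply the claim for $j$ inside $P_i$ with parameter $M_i$, obtaining $W_0,\dots,W_j$, $A$ and $M'$. If $V_A$ is undefined, put $V_A=W_0$. Otherwise $W_0,\dots,W_j,V_A$ is a chain, and we are done unless $V_A$ is $M'$-porous for $A$. In that case let $\alpha\ge2\rho$ be the density of $A$ on $V_A$. Let $\beta'\ge\beta$ be the proportion covered by the sparse progressions, and let $\alpha'$ be the largest density on any of the progressions. Then
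\[
\alpha\le\beta\rho/2+\beta'\rho+(1-\beta')\alpha'\le\tfrac34\beta'\alpha+(1-\beta')\alpha',
\]
so $\alpha'\ge(1+\beta/4)\alpha$. Replace $V_A$ by the progression of density $\alpha'$.

In both cases the new $V_A$ has length at least $M_i$ and lies in a translate of $W_0$. So we may continue with $P_{i+1}=V_A^\circ\subseteq W_0\subseteq P_i$. Each class can be updated only $O(\beta^{-1}\log t)$ times, so the process succeeds within $S$ rounds. This proves the claim.

For $j=n$ such a chain would contradict Lemma 7. Hence $J<2^{E_n}$, and
\[
\log E_n\le(2S)^n\log2E\le C^n2^{n^2}t^n(\log t)^{n+1}.\qquad\Box
\]

\section{\small FURTHER BOUNDS}

Lemma 6 also applies to arithmetic progressions. Let $W(t,k)$ be the van der Waerden number for $t$ classes and $k$ terms. Gowers [7] proved $W(t,k)\le2^{2^{t^{2^{2^{k+9}}}}}$. Two of these five exponentials in $k$ can be removed.

\hd{Theorem 3.} Let $k\ge3$ and $0<\delta\le1/2$. If $\log\log N\ge C^k\log^2(1/\delta)$, then every subset of $[N]$ of density at least $\delta$ contains a progression of length $k$. Hence $W(t,k)\le2^{2^{C^k\log^2t}}$ for $t\ge2$.

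\hd{Proof.} Let $K=\lceil\delta^{-C^k}\rceil$, and let $E\le\delta^{-O(1)^k}$ be the exponent in Lemma 6 for this $K$ and $m=k-1$. Let $p\ge M^E$ be prime, and let $A\subseteq[p]$ have density $\alpha\ge\delta/2$ and no progression of length $k$. We show that $A$ has density greater than $(1+1/(8k))\alpha$ on some progression of length $M$ in $[p]$.

Suppose not, and apply Lemma 6 to $f=1_A$. Then $g\le(1+1/(8k))\alpha$ and $\E g\ge\alpha-1/K$. So $g<\alpha/2$ on at most $p/(2k)$ points. With $\gamma=(\alpha/2)^k$, it follows that for every $h$
\[
\E_{x\in\Z_p}\prod_{i=0}^{k-1}g(x+ih)\ge\gamma/2 .
\]
Put $u=f-g$, extended with period $p$. Let $\phi$ be the function of order $k-1$ with all $g_\omega=u$ and $w(h)=\E_z\prod_\omega u(z+\omega\cdot h)$. The Gowers norm of $u$ satisfies $\|u\|_{U^k}^{2^k}=\langle u,\phi\rangle\le1/K$.

The generalized von Neumann inequality (see [13, \S2]) states that, for a prime $p>k$ and functions $v,f_i:\Z_p\to[-1,1]$,
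\[
\Bigl|\E_{x,h}\,v(h)\prod_{i=0}^{k-1}f_i(x+ih)\Bigr|\le\min_i\|f_i\|_{U^k}.
\]
Take $v=1_{[H]}$ with $H=\lfloor\gamma p/(8k)\rfloor$, and replace $g$ by $f$ one factor at a time. We get
\[
\E_{x\in\Z_p}\E_{h\in[H]}\prod_if(x+ih)\ge\gamma/2-k(p/H)K^{-2^{-k}}\ge\gamma/4 .
\]
At most a proportion $\gamma/8$ of the pairs $(x,h)$ involve reduction mod $p$. So $A$ contains a progression of length $k$, a contradiction.

Starting from density $\delta/2$, some number $s=O(k\log(1/\delta))$ of these increments would give density greater than 1. Choose primes $p_0=2$ and $p_i^E\le p_{i+1}\le2p_i^E$, so that $\log p_s\le(2E)^s$. Under the hypothesis of the theorem $N\ge2p_s/\delta$. Our set then has density at least $\delta/2$ on an interval of length $p_s$. If it had no progression of length $k$, we could carry out all $s$ increments. $\Box$

\medskip
The interest of Theorem 3 lies in its dependence on $k$. For fixed $k$, Leng, Sah and Sawhney [14] proved such a bound with an unspecified power of $\log(1/\delta)$, and [15] announces a far stronger, quasipolynomial dependence on $\delta$.

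The infinite form of Theorem 1, left open in [2], is Hindman's theorem [16]. On the quantitative side, the lower bound of [4] suggests the following.

\hd{Question.} Is $J(2,n)\le2^{2^{Cn}}$?

\medskip
We have neither proved nor disproved this. Our third exponential has two sources. The cubes counted in Lemma 7 have density doubly exponentially small in $n$, and the induction in Lemma 4 raises its exponent to a fixed power in each dimension. A doubly exponential bound by this method would have to avoid both losses.

\begin{center}BIBLIOGRAPHY\end{center}
\begin{enumerate}\small
\item I. Schur, \"Uber die Kongruenz $x^m+y^m\equiv z^m \pmod p$, Jahresber. Deutsch. Math.-Verein. 25 (1916), 114--117.
\item J. H. Sanders, A generalization of Schur's theorem, thesis, Yale University (1968); arXiv, December 2017.
\item A. D. Taylor, Bounds for the disjoint unions theorem, J. Combin. Theory Ser. A 30 (1981), 339--344.
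\item J. Balogh, S. Eberhard, B. Narayanan, A. Treglown and A. Z. Wagner, An improved lower bound for Folkman's theorem, Bull. London Math. Soc. 49 (2017), 745--747.
\item T. Sanders, Bootstrapping partition regularity of linear systems, arXiv:1904.07581.
\item J. Chapman and S. Prendiville, On the Ramsey number of the Brauer configuration, Bull. London Math. Soc. 52 (2020), 316--334.
\item W. T. Gowers, A new proof of Szemer\'edi's theorem, Geom. Funct. Anal. 11 (2001), 465--588.
\item W. M. Schmidt, Small Fractional Parts of Polynomials, CBMS Regional Conference Series 32, Amer. Math. Soc. (1977).
\item B. Green and T. Tao, New bounds for Szemer\'edi's theorem, II: a new bound for $r_4(N)$, in Analytic Number Theory, Cambridge Univ. Press (2009), 180--204.
\item T. Tao and V. Vu, Additive Combinatorics, Cambridge Univ. Press (2006).
\item W. T. Gowers, Decompositions, approximate structure, transference, and the Hahn--Banach theorem, Bull. London Math. Soc. 42 (2010), 573--606.
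\item O. Reingold, L. Trevisan, M. Tulsiani and S. Vadhan, Dense subsets of pseudorandom sets, Proc. 49th FOCS (2008), 76--85.
\item W. T. Gowers and J. Wolf, The true complexity of a system of linear equations, Proc. London Math. Soc. 100 (2010), 155--176.
\item J. Leng, A. Sah and M. Sawhney, Improved bounds for Szemer\'edi's theorem, arXiv:2402.17995.
\item OpenAI, Quasipolynomial bounds for arithmetic progressions, preprint (2026), github.com/openai/math.
\item N. Hindman, Finite sums from sequences within cells of a partition of $N$, J. Combin. Theory Ser. A 17 (1974), 1--11.
\end{enumerate}

\end{document}
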